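\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,esint,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sK}{\mathscr K}
\newcommand{\sI}{\mathscr I}
\newcommand{\dif}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cell}[1]{[\![#1]\!]}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks

\begin{document}

\title[The Landau--Coulomb equation with critical data]{The inhomogeneous Landau--Coulomb equation\\ with large data in a critical Kato class}
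\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local well-posedness of the spatially inhomogeneous Landau--Coulomb equation on the torus for large, unbounded initial data in a scaling critical class. The datum is free of vacuum and is dominated by a function of the velocity in a weighted Kato class. Neither regularity nor smallness is assumed. The class contains weighted $L^p_vL^\infty_x$ for all $p>3/2$, the Lorentz endpoint $L^{3/2,1}_vL^\infty_x$, and densities of infinite entropy. We construct a classical solution with pointwise bounds, show that it is unique in a scale invariant class, and prove that it depends continuously on the datum in $L^1$. The critical term in the difference of two solutions is estimated through the Kolmogorov semigroup, which is also used in the theory of singular kinetic equations \cite{HZZZ}.
\end{abstract}

\subjclass[2020]{35Q82; 35Q20; 35A01; 35A02}
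\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Cauchy problem for the Landau equation with Coulomb interaction on $\T^3\times\R^3$:
\begin{equation}\label{L}
\cT f:=(\partial_t+v\cdot\nabla_x)f=\cQ(f,f),\qquad f(0)=f_0.
\end{equation}
Here $f(t,x,v)\ge0$ is the density of particles with position $x$ and velocity $v$, and
\[
\cQ(f,g):=\dv\big(A[f]\nabla g-b[f]g\big)=A[f]:\nabla^2g+fg,
\]
\[
A[f]:=a*f,\qquad a(y):=\frac1{8\pi|y|}\Big(I-\frac{y\otimes y}{|y|^2}\Big),\qquad b[f]:=\dv A[f]=\nabla\frac1{4\pi|\cdot|}*f .
\]
Convolutions, and derivatives without a subscript, act on $v$. Note that $\dv b[f]=-f$.

Let us first see what scaling predicts. The rescaling of \eqref{L} which preserves the size of the diffusion matrix is
\[
f_\lambda(t,x,v):=\lambda^2f(\lambda^2t,\lambda^3x,\lambda v).
\]
It leaves invariant the norm of $L^{3/2}_vL^\infty_x$, and also the quantities
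\[
\sup_t\,t\|f(t)\|_{L^\infty}\qquad\text{and}\qquad\sup_{t,x,v}\int_{\R^3}\frac{f(t,x,v-y)}{|y|}\dif y=4\pi\|\operatorname{tr}A[f]\|_{L^\infty}.
\]
So the critical exponent is $3/2$, and bounded data lie well inside the subcritical range. For the spatially homogeneous equation the critical exponent has been reached \cite{GGL}. For the inhomogeneous equation with large rough data, the existence theorem of Henderson, Snelson and Tarfulea \cite{HST20} and the uniqueness theorems \cite{HST20,HW,Wa26} are set in weighted $L^\infty$. To our knowledge it has been open whether \eqref{L} is well posed for such data at the critical level, or even in $L^p_vL^\infty_x$ for one finite $p$. We give a positive answer for all $p>3/2$ and in a critical space.

\subsection{Main results}

For a function $h$ on $\R^3$ put
\[
\kappa_h(\lambda):=\sup_v\int_{|y|<\lambda}\frac{|h(v-y)|}{|y|}\dif y,\qquad\|h\|_\sK:=\|h\|_{L^1}+\kappa_h(\infty).
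\]
We write $h\in\sK$ if $\|h\|_\sK<\infty$ and $\kappa_h(\lambda)\to0$ as $\lambda\to0$. These are the integrable functions of the classical Kato class \cite{AS}. We assume that for some $0\le h\in\sK$ and $\delta\in(0,1]$:
\begin{enumerate}[\bf(H1)]
\item $0\le f_0(x,v)\le\jp v^{-14}h(v)$ almost everywhere.
\item For each $\bar x$ there is $\bar v$ with $|\bar v|\le1/\delta$ such that $f_0\ge\delta$ almost everywhere on $B_\delta(\bar x)\times B_\delta(\bar v)$.
\end{enumerate}
The second condition excludes vacuum, as in the uniqueness theorems of \cite{HST20,HW}.

\begin{definition}\label{def}
A function $u$ on $(0,T]\times\T^3\times\R^3$ is \emph{regular} if $u$, $\nabla u$, $\nabla^2u$ and the distribution $\cT u$ are continuous, and $\nabla^2u$ is locally H\"older continuous in $(x,v)$ with some fixed exponent, locally uniformly in $t$. A \emph{solution} of \eqref{L} on $(0,T]$ is a regular $f\ge0$ such that $\cT f=\cQ(f,f)$, $f(t)\to f_0$ in $L^1(\T^3\times\R^3)$ as $t\to0$, and
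\[
N(f):=\sup_{0<t\le T,\ x\in\T^3}\Big(\|\jp\cdot^3f(t,x,\cdot)\|_\sK+t\|\jp\cdot^3f(t,x,\cdot)\|_{L^\infty}\Big)<\infty .
\]
\end{definition}

Up to its behaviour at large velocities, $N(f)$ is scale invariant. It is not required to be small.

\begin{theorem}\label{main1}
Under {\bf(H1)} and {\bf(H2)} there is $T=T(h,\delta)>0$ such that \eqref{L} has a solution $f$ on $(0,T]$. It satisfies $t\|f(t)\|_{L^\infty}\to0$ as $t\to0$.
\end{theorem}

\begin{theorem}\label{main2}
Any other solution with datum $f_0$ agrees with $f$ on their common interval of definition. For fixed $h$ and $\delta$, the map $f_0\mapsto f$ is continuous from $L^1$ to $C([0,T];L^1)$.
\end{theorem}

Both statements are contained in Theorem \ref{full}, which also gives pointwise bounds on $f$, $\nabla f$ and $\nabla^2f$.

\begin{remark}
(i) By H\"older's inequality, $\sK$ contains $L^1\cap L^p$ for $p>3/2$, and also $L^1\cap L^{3/2,1}$. An example at the endpoint is $|v|^{-2}|\log|v||^{-1-\eps}\one_{|v|<1/2}$ with $\eps>0$.

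(ii) For every $k\in L^1(\R)$ the function $h(v)=k(v_1)\one_{|v|<1}$ satisfies $\kappa_h(\lambda)\lesssim\lambda\|k\|_{L^1}$. Hence the datum may have infinite entropy and may lie in no $L^p$ with $p>1$.

(iii) The theorems have limitations. We treat neither vacuum nor $x\in\R^3$. The space $\sK$ does not contain all of $L^1\cap L^{3/2}$, where the diffusion matrix can be unbounded. The exponent $14$ has not been optimized, and \cite{HST20} needs less decay for bounded data.
\end{remark}

\subsection{Sketch of proofs and structure of the paper}

If $f$ and $g$ are solutions, their difference $w$ solves
\[
\cT w=\cQ(f,w)+\cQ(w,g).
\]
The source contains $A[w]:\nabla^2g$, and $\nabla^2g$ is of size $g/t$. So Gronwall's lemma does not apply. One would like to show that the velocity average $A[w]$ is much smaller than $w$. Applying $a*$ to the equation does not achieve this, because
\[
[\cT,a*]w=\int a(y)\,y\cdot\nabla_xw(v-y)\,\dif y
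\]
costs a whole derivative in $x$, and hypoellipticity returns only $2/3$ of one.

Hao, Zhang, Zhu and Zhu \cite[Section 3]{HZZZ} met this mismatch in their paracontrolled calculus for kinetic equations. Their remedy is to avoid the generator and work with the Kolmogorov semigroup, following the frequencies along the shear $(\xi,\eta)\mapsto(\xi,\eta+t\xi)$. The one term which Schauder estimates cannot handle is then evaluated in Fourier variables. Our argument uses the same semigroup, although not the paracontrolled ansatz itself. We regard $w$ as a solution of the constant coefficient Kolmogorov equation with a rough source. Under the shear a frequency stays near $\eta=0$ only for a time $1/|\xi|$, so velocity averages gain a factor $t^{1/4}$ in $L^2$ (Lemma \ref{semi}). This gain is a form of the averaging lemmas of \cite{GLPS,Bo}. Our data need not be in $L^2$, but a qualitative gain survives for every equi-integrable source (Proposition \ref{avg}).

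Criticality causes two more difficulties. First, $w$ does not vanish at $t=0$ at any power rate, so a small multiple of $1/t$ is still not harmless. We use the divergence structure and the H\"older continuity of the dual solution. They show that a source acting at time $s$ influences time $t$ only with a factor $(s/t)^{\alpha/2}$ (Proposition \ref{dual}).

Second, the existence proof threatens to be circular. We bound $f$ by a velocity convolution of $h$ (Proposition \ref{major}), but the constant depends on the upper bound for $A[f]$ which we are trying to prove. We write $h$ as a smooth function plus a small one, as in Kato's theory of the Navier--Stokes equations \cite{Ka}. A comparison argument then makes the large constant multiply only the small part.

Section \ref{sec2} collects facts on the Kato class and the Landau coefficients, and the local estimates that we quote. Section \ref{sec3} contains the semigroup estimates. Section \ref{sec4} treats linear equations whose coefficients come from a given solution. The main theorems are proved in Section \ref{sec5}.

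\subsection{Further relevant literature}

In the homogeneous case, Fournier \cite{Fo} proved uniqueness in $L^1_tL^\infty_v$, and Guillen and Silvestre \cite{GS} excluded blow-up. Golding, Gualdani and Loher \cite{GGL} constructed global smooth solutions for data in $L^{3/2}$. Smooth solutions are known to exist even for weighted $L^1$ data \cite{DGGL,Ji}. These global results use the monotonicity of the Fisher information, which is not available for \eqref{L}.

In the inhomogeneous case the theory near Maxwellians goes back to Guo \cite{Gu}. See \cite{DLSS} for small data of low regularity, and \cite{OW,KS} for recent well-posedness results in bounded domains. For large data the closest work is \cite{HST19,HST20}. There, existence is proved for bounded data with polynomial decay, and uniqueness for H\"older data without vacuum. Henderson and Wang \cite{HW} weakened the H\"older condition in $v$ to a logarithmic modulus of continuity. Wang \cite{Wa26} has recently returned to weak--strong uniqueness for these bounded solutions, with an argument involving duality. We claim no novelty for bounded data. See also \cite{GHS} for pointwise bounds and blow-up criteria, and \cite{DS} for uniqueness of weak solutions to the non-cutoff Boltzmann equation.

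Several of our tools are borrowed. The De Giorgi estimates come from \cite{PP,GIMV,GM}, and the Schauder estimate from \cite{HW}. The change of variables at large velocities is from \cite{CSS}; see also \cite{HS}. Lower barriers which move with the transport appear in \cite{HST19}. Deducing kernel bounds from weighted integral estimates is Aronson's method \cite{Ar}. Like \cite{HZZZ}, we localize with polynomial weights.

\subsection{Notations and conventions}

We put $\T^3=\R^3/\mathbb Z^3$ and identify functions on $\T^3$ with periodic functions. Also $\jp v=(1+|v|^2)^{1/2}$, and $\fint$ denotes an average. The symbols $\lesssim$ and $\asymp$ hide constants whose dependence is stated in each section. All times are at most $1$, except in Definition \ref{def} and Theorem \ref{smooth}. The following objects are used throughout.
\[
\begin{array}{l|l}\hline
Q_r(z_0),\ z_0=(t_0,x_0,v_0)&\{t_0-r^2<t\le t_0,\ |x-x_0-(t-t_0)v_0|<r^3,\ |v-v_0|<r\}\\[2pt]
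K_r(v)&r^{-3}(1+|v|/r)^{-6}\\[2pt]
G^h_t,\ \text{or simply }G_t&K_{\sqrt t}*h\\[2pt]
\Sigma(v)&\text{the positive symmetric matrix with }|\Sigma(v)e|^2=\jp v^{-3}(|e|^2+|v\times e|^2)\\[2pt]
\cell u(t,v)&\big(\fint_{t/2}^t\int_{\T^3}\fint_{B_{\sqrt t}(v)}|u(s,x,v')|^2\,\dif v'\dif x\dif s\big)^{1/2}\\\hline
\end{array}
\]

\section{Preliminaries}\label{sec2}

\subsection{The Kato class}

For every $\lambda>0$,
\[
\|u\|_\sK\le\kappa_u(\lambda)+(1+\lambda^{-1})\|u\|_{L^1}.
\]
Truncation and mollification do not increase $\kappa_h$. Hence the mollifications of $h\in\sK$ converge to $h$ in $\sK$, and a nonnegative $h\in\sK$ is a limit in $\sK$ of nonnegative $C_c^\infty$ functions. Moreover, $\sum|u_n|\in\sK$ if $u_n\in\sK$ and $\sum\|u_n\|_\sK<\infty$.

\begin{lemma}\label{kato}
Let $0\le h\in\sK$ and $0<s\le t\le1$.
\begin{enumerate}[(i)]
\item $K_{\sqrt t}*G_s\lesssim G_t$. If $s\ge t/L$ and $|v-v'|\le L\sqrt t$, then $G_s(v')\asymp G_t(v)$ with constants depending on $L$.
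\item $\|G_t\|_\sK\lesssim\|h\|_\sK$ and $\kappa_{G_t}\lesssim\kappa_h$. Moreover $\sup_t\int_{\{G_t>\Lambda\}}G_t\to0$ as $\Lambda\to\infty$.
\item The quantity
\[
\eps_h(t):=t\|G_t\|_{L^\infty}+\sqrt t\,\big\||\cdot|^{-2}*G_t\big\|_{L^\infty}
\]
is bounded by $C\|h\|_\sK$ and tends to $0$ as $t\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The second assertion holds for the kernels. For the first we show $K_r*K_\rho\lesssim K_r$ for $\rho\le r$. At $|v|\le r$ this follows from $K_r\le r^{-3}$. At $|v|>r$, use $K_r(v-y)\lesssim K_r(v)$ for $|y|\le|v|/2$, and $K_\rho(y)\lesssim\rho^3|v|^{-6}\lesssim K_r(v)$ for $|y|>|v|/2$.

(ii) The mass $c=\|K_r\|_{L^1}$ does not depend on $r$, and the norms are translation invariant. For the last assertion, note that $G_t\one_{\{G_t>\Lambda\}}\le2(G_t-\Lambda/2)_+\le2K_{\sqrt t}*(h-\Lambda/(2c))_+$.

(iii) With $r=\sqrt t$ we have
\[
r^2K_r(y)+r\,(K_r*|\cdot|^{-2})(y)\lesssim\frac r{(r+|y|)^2}\le\min\Big\{\frac1{|y|},\frac r{|y|^2}\Big\}.
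\]
Thus $\eps_h(t)\lesssim\kappa_h(r^{1/4})+r^{1/2}\|h\|_{L^1}$.
\end{proof}

\subsection{The Landau coefficients}

The eigenvalues of $\Sigma(v)$ are $\jp v^{-3/2}$, $\jp v^{-1/2}$, $\jp v^{-1/2}$. Therefore
\begin{equation}\label{Sig}
|\Sigma(v)|\le1,\qquad|\Sigma(v)^{-1}|=\jp v^{3/2},\qquad\det\Sigma(v)=\jp v^{-5/2}.
\end{equation}
Also $\Sigma(v)^2\asymp\Sigma(v')^2$ as quadratic forms when $|v-v'|\le2$. The bounds below are standard; compare \cite{CSS,HST20}.

\begin{lemma}\label{coef}
For a function $u$ on $\R^3$, $e\in\R^3$ and $r\in(0,1]$,
\[
|e\cdot A[u](v)e|\lesssim\|\jp\cdot^3u\|_\sK\,|\Sigma(v)e|^2,\qquad
|b[u](v)|\lesssim\jp v^{-2}\big(r^{-1}\|\jp\cdot^2u\|_\sK+r\|\jp\cdot^2u\|_{L^\infty}\big).
\]
If $u\ge\frac\delta2\one_{B_{\delta/2}(\bar v)}$ with $|\bar v|\le1/\delta$, then $A[u]\ge c(\delta)\Sigma^2$.
\end{lemma}

\begin{proof}
Let $y=v-v_*$, so that $8\pi\,e\cdot a(y)e=|y\times e|^2|y|^{-3}$. If $|y|\ge\jp v/2$, this is at most $C\jp v^{-3}(|v\times e|^2+|v_*|^2|e|^2)$. If $|y|<\jp v/2$, then $\jp{v_*}\ge\jp v/2$, and it is at most $C\jp v^{-3}\jp{v_*}^3|e|^2/|y|$. This gives the first bound. For $b$ use the same two regions, and split the second one at $|y|=r$.

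For the lower bound, $|y|\lesssim\jp v$ on $B_{\delta/2}(\bar v)$, and
\[
\fint_{B_{\delta/2}(\bar v)}|(v-v_*)\times e|^2\dif v_*=|(v-\bar v)\times e|^2+\frac{\delta^2}{10}|e|^2\ge c(\delta)\big(|v\times e|^2+|e|^2\big).\qedhere
\]
\end{proof}

\subsection{Known results and local estimates}

Weak solutions and subsolutions are understood as in \cite[Definition 1]{GM}. In particular they belong to $L^\infty_tL^2_{x,v}\cap L^2_{t,x}H^1_v$. We write $Q_r=Q_r(0)$.

\begin{theorem}\label{known}
Let $\Lambda\ge1$. Let $\bar A$ be symmetric and measurable, with $\Lambda^{-1}I\le\bar A\le\Lambda I$, and let $|\bar B|\le\Lambda$ in $Q_1$.
\begin{enumerate}[(i)]
\item {\rm(\cite[Proposition 12]{GM})} If $u\ge0$ is a weak subsolution of $\cT u=\dv(\bar A\nabla u)+\bar B\cdot\nabla u+S$ in $Q_1$, then for $p=1,2$,
\[
\|u\|_{L^\infty(Q_{1/2})}\le C(\Lambda)\big(\|u\|_{L^p(Q_1)}+\|S\|_{L^\infty(Q_1)}\big).
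\]
\item {\rm(\cite[Theorem 7]{GM})} If $u$ is a weak solution of this equation with $|u|\le1$ and $|S|\le\Lambda$, then $\|u\|_{C^\alpha(Q_{1/2})}\le C(\Lambda)$ for some $\alpha=\alpha(\Lambda)\in(0,1/2]$.
\item {\rm(\cite[Theorem 1.1]{HW} and interpolation in $v$)} Let $\alpha\in(0,1)$, and let $X$ be the space of bounded functions which are $C^{\alpha/3}$ in $x$ and $C^\alpha$ in $v$, uniformly in $t$. Suppose that $\cT u=\bar A:\nabla^2u+\bar cu$ in $Q_1$, with $u,\nabla^2u\in X(Q_1)$ and $\|\bar A\|_{X(Q_1)}+\|\bar c\|_{X(Q_1)}\le\Lambda$. Then
\[
\|\nabla u\|_{L^\infty(Q_{1/2})}+\|\nabla^2u\|_{X(Q_{1/2})}\le C(\Lambda,\alpha)\|u\|_{L^\infty(Q_1)}.
\]
\end{enumerate}
\end{theorem}

It matters that (iii) needs no regularity in time. We also use the existence and continuation theory for smooth data. In \cite{HST19,HST20} it is stated for $x\in\R^3$, and periodicity follows from uniqueness of smooth solutions.

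\begin{theorem}[\cite{HST19,HST20}]\label{smooth}
Let $0\le g_0\in C_c^\infty(\T^3\times\R^3)$ satisfy {\bf(H2)}. There are $T^*\in(0,\infty]$ and a continuous $g\ge0$ on $[0,T^*)\times\T^3\times\R^3$ with the following properties. It is smooth for $t>0$, solves \eqref{L} with $g(0)=g_0$, and $\jp v^mg$ is bounded on $[0,T']$ for all $m$ and all $T'<T^*$. If $T^*<\infty$, then $\jp v^8g$ is unbounded on $[0,T^*)$.
\end{theorem}

Next we adapt Theorem \ref{known}(i) and (ii) to the degeneracy at large velocities.

\begin{lemma}\label{local}
Let $r\le1$. Suppose that in $Q_r(z_0)$,
\[
\Lambda^{-1}\Sigma^2\le A\le\Lambda\Sigma^2,\qquad|B|\le\Lambda r^{-1}\jp v^{-3/2},\qquad0\le c\le\Lambda r^{-2}.
\]
Consider the equation $\cT u=\dv(A\nabla u)+B\cdot\nabla u+cu+S$. With constants and $\alpha\in(0,1/2]$ depending only on $\Lambda$, the following hold.
\begin{enumerate}[(i)]
\item A continuous weak subsolution $u\ge0$ satisfies, for $p=1,2$,
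\[
u(z_0)^p\lesssim\jp{v_0}^5\fint_{Q_r(z_0)}u^p+\big(r^2\|S\|_{L^\infty(Q_r(z_0))}\big)^p.
\]
\item If $S=0$, a bounded weak solution satisfies, for $\rho\le r$ and $z\in Q_\rho(z_0)$,
\[
|u(z)-u(z_0)|\lesssim\jp{v_0}(\rho/r)^\alpha\sup_{Q_r(z_0)}|u|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
With $\Sigma_0=\Sigma(v_0)$, change variables by
\begin{equation}\label{cv}
t=t_0+r^2t',\qquad x=x_0+r^2t'v_0+r^3\Sigma_0x',\qquad v=v_0+r\Sigma_0v'.
\end{equation}
By \eqref{Sig}, $Q_1$ is mapped onto a subset of $Q_r(z_0)$ of relative measure $\jp{v_0}^{-5}$. The equation keeps its form. Its coefficients become $\Sigma_0^{-1}A\Sigma_0^{-1}$, $r\Sigma_0^{-1}B$ and $r^2c$, and the source becomes $r^2S$. The new matrix is uniformly elliptic, and the other two coefficients are bounded, uniformly in $v_0$. Now (i) is Theorem \ref{known}(i) for $e^{-\Lambda t'}u$.

For (ii), put $\theta=\jp{v_0}^{3/2}\rho/r$. The point $z$ corresponds to a point of $Q_\theta$. If $\theta\le1/2$, Theorem \ref{known}(ii) with source $r^2cu$ gives the bound $C\theta^\alpha\sup|u|$. If $\theta>1/2$, this bound is trivial.
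\end{proof}

\section{The kinetic semigroup and averaging estimates}\label{sec3}

\subsection{Semigroup estimates}

Let $P_\sigma$ be the semigroup generated by $\Delta_v-v\cdot\nabla_x$. Up to the reflection $v\mapsto-v$ it is the semigroup of \cite[Section 3]{HZZZ}. It is given by
\[
P_\sigma u(x,v)=\int_{\R^6}p_\sigma(x-x'-\sigma v',v-v')u(x',v')\,\dif x'\dif v',\qquad p_\sigma(x,v)=\sigma^{-6}p_1(\sigma^{-3/2}x,\sigma^{-1/2}v),
\]
where $p_1$ is a Gaussian density. In Fourier variables $(\xi,\eta)\in2\pi\mathbb Z^3\times\R^3$,
\begin{equation}\label{four}
\widehat{P_\sigma u}(\xi,\eta)=\exp\Big(-\int_0^\sigma|\eta+\theta\xi|^2\dif\theta\Big)\,\hat u(\xi,\eta+\sigma\xi).
\end{equation}
For a vector field $H$ and a real $\varphi\in C_c^\infty(\R^3)$, define
\[
\sI H(t):=\int_0^tP_{t-s}\dv H(s)\,\dif s,\qquad J_\varphi H(t,x):=\int\varphi(v)\,\sI H(t,x,v)\,\dif v.
\]

\begin{lemma}\label{semi}
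Let $t\le1$. The following estimates hold with constants which depend on $\varphi$ but do not change when $\varphi$ is translated.
\begin{enumerate}[(i)]
\item If $H$ vanishes outside the time interval $(s/2,s)$, where $s=2^{-i}t$ and $i\in\mathbb N_0$, then
\[
\|J_\varphi H\|_{L^2((t/2,t)\times\T^3)}\lesssim s^{1/2}\int\|H(\cdot,\cdot,v)\|_{L^2_{t,x}}\dif v.
\]
\item $\|J_\varphi H\|_{L^2((0,t)\times\T^3)}\lesssim t^{3/4}\|H\|_{L^2((0,t)\times\T^3\times\R^3)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The kernel of $P_\sigma\dv$ is $\nabla_vp_\sigma+\sigma\nabla_xp_\sigma$, whose $L^1$ norm is $C\sigma^{-1/2}$. By Minkowski's inequality,
\[
\|J_\varphi H(t')\|_{L^2_x}\lesssim\|\varphi\|_{L^\infty}\int\!\!\int_0^{t'}(t'-s')^{-1/2}\|H(s',\cdot,v)\|_{L^2_x}\,\dif s'\dif v.
\]
For $i\le1$ apply Young's inequality in time. For $i\ge2$ use $t'-s'\ge t/4$ and the Cauchy--Schwarz inequality in $s'$.

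(ii) Put $\zeta=\eta+\sigma\xi$. The integral in \eqref{four} equals
\[
\sigma|\zeta|^2-\sigma^2\zeta\cdot\xi+\sigma^3|\xi|^2/3\ge\sigma|\zeta|^2/4.
\]
By Parseval's identity,
\[
|\widehat{J_\varphi H}(t',\xi)|\lesssim\int_0^{t'}\!\!\int|\hat\varphi(\zeta-\sigma\xi)|\,|\zeta|e^{-\sigma|\zeta|^2/4}\,|\hat H(t'-\sigma,\xi,\zeta)|\,\dif\zeta\dif\sigma.
\]
We apply the Cauchy--Schwarz inequality, using
\[
\int_0^t\!\!\int|\hat\varphi(\zeta-\sigma\xi)|\sigma^{-1/2}\,\dif\zeta\dif\sigma\lesssim t^{1/2},\qquad\sigma^{1/2}|\zeta|^2e^{-\sigma|\zeta|^2/2}\le|\zeta|.
\]
After integrating in $t'$ and summing over $\xi$, we find
\[
\|J_\varphi H\|_{L^2}^2\lesssim t^{1/2}\|H\|_{L^2}^2\,\sup_{\xi,\zeta}\int_0^t|\hat\varphi(\zeta-\sigma\xi)|\,|\zeta|\,\dif\sigma.
\]
Finally, $|\zeta|\le|\zeta-\sigma\xi|+t|\xi|$ and $\int_\R|\xi|\jp{\zeta-\sigma\xi}^{-2}\dif\sigma\le\pi$. So the supremum is at most $Ct$.
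\end{proof}

\subsection{Averaging for sources of critical size}

The localized norms $\cell\cdot$ have the following properties, by the Minkowski and Cauchy--Schwarz inequalities and Fubini's theorem:
\begin{gather}
\cell{k*u}(t,v)\le\int|k(y)|\,\cell u(t,v-y)\,\dif y,\label{c1}\\
\int_{t/2}^t\!\iint|u_1||u_2|\le\frac t2\int\cell{u_1}(t,v)\,\cell{u_2}(t,v)\,\dif v,\label{c2}\\
\int\|u(\cdot,\cdot,v)\|_{L^2((t/2,t)\times\T^3)}\,\dif v\le t^{1/2}\int\cell u(t,v)\,\dif v.\label{c3}
\end{gather}

\begin{proposition}\label{avg}
Let $0\le h\in\sK$ and $\varphi\in C_c^\infty(\R^3)$. There is a function $\omega$, depending only on $h$ and $\varphi$, with $\omega(t)\to0$ as $t\to0$, for which the following holds. If $\cell H(s,v)\le s^{-1/2}G_s(v)$ for all $s\le t$ and all $v$, then
\[
\sup_v\,\cell{\varphi*\sI H}(t,v)\le\omega(t).
\]
\end{proposition}

\begin{proof}
It suffices to bound $t^{-1/2}\|J_{\tilde\varphi}H\|_{L^2((t/2,t)\times\T^3)}$ uniformly over $\tilde\varphi=\varphi(v_0-\cdot)$, $v_0\in\R^3$. Let $\Lambda\ge1$ and $s_i=2^{-i}t$. Write the restriction of $H$ to the time interval $(s_i/2,s_i)$ as $H_i'+H_i''$, where $H_i'$ is the part on $\{v:G_{s_i}(v)\le\Lambda\}$.

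By Lemma \ref{kato}(i), $\cell{H_i'}(s_i,v)$ vanishes unless $G_{s_i}(v)\le C\Lambda$. Likewise $\cell{H_i''}(s_i,v)$ vanishes unless $G_{s_i}(v)>\Lambda/C$. Then \eqref{c2} and \eqref{c3} give
\[
\|H_i'\|_{L^2}^2\lesssim\Lambda,\qquad\|H_i'\|_{L^1_vL^2_{t,x}}\lesssim1,\qquad\|H_i''\|_{L^1_vL^2_{t,x}}\lesssim m(\Lambda):=\sup_s\int_{\{G_s>\Lambda/C\}}G_s.
\]
We use both parts of Lemma \ref{semi} for $H_i'$, and part (i) for $H_i''$. The quantity to be estimated is then at most a constant times
\[
\sum_{i\ge0}\Big(\min\big\{2^{-i/2},t^{1/4}\Lambda^{1/2}\big\}+2^{-i/2}m(\Lambda)\Big)\lesssim t^{1/8}\Lambda^{1/4}+m(\Lambda).
\]
Choose $\Lambda=t^{-1/4}$ and apply Lemma \ref{kato}(ii).
\end{proof}

\section{Linear kinetic equations with Landau coefficients}\label{sec4}

In this section $f$ is a solution on $(0,T]$ with $N(f)\le N$, and its datum satisfies {\bf(H1)} and {\bf(H2)}. We write $A=A[f]$ and $b=b[f]$. Constants depend only on $N$, $\delta$ and $\|h\|_\sK$, unless stated otherwise. By Lemma \ref{coef},
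\begin{equation}\label{up}
A\lesssim\Sigma^2,\qquad|b|\lesssim t^{-1/2}\jp v^{-2},\qquad0\le f\le N/t.
\end{equation}

\subsection{Pointwise estimates}

\begin{lemma}\label{sub}
Let $u$ be regular, let $S\ge0$ be continuous, and suppose that
\begin{equation}\label{ineq}
\cT u\le A:\nabla^2u+fu_++S.
\end{equation}
Then, locally and in the weak sense,
\begin{equation}\label{ineq2}
\cT u_+\le\dv(A\nabla u_+)-b\cdot\nabla u_++fu_++S=\nabla^2:(Au_+)-2\dv(bu_+)+S.
\end{equation}
In particular, if $u\in C([s,t];L^1)$ is regular and $\cT u=\cQ(f,u)+S$ with $S$ of any sign, then
\begin{equation}\label{contr}
\|u(t)\|_{L^1}\le\|u(s)\|_{L^1}+\int_s^t\|S\|_{L^1}.
\end{equation}
\end{lemma}

\begin{proof}
For a convex nondecreasing $\beta\in C^2$,
\[
\cT\beta(u)\le A:\nabla^2\beta(u)+\beta'(u)(fu_++S).
\]
Let $\beta$ tend to the positive part, and use $\dv A=b$ and $\dv b=-f$. This gives \eqref{ineq2}. Composing first with another convex nondecreasing function gives the subsolution property in the sense of \cite{GM}.

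For \eqref{contr}, apply \eqref{ineq2} to $\pm u$ with sources $S_\pm$. Test with a cutoff in $v$, which can be removed because $A$ and $b$ are bounded away from $t=0$. The case $s=0$ follows by continuity.
\end{proof}

\begin{lemma}\label{lower}
There is $T_0=T_0(N,\delta)\in(0,1]$ such that $A\asymp\Sigma^2$ for $t\le T\wedge T_0$.
\end{lemma}

\begin{proof}
Fix $\bar x$, and let $\bar v$ be as in {\bf(H2)}. On $\R^6$ define
\[
\beta(t,x,v):=\delta-\delta^{-1}\big(|v-\bar v|^2+|x-\bar x-tv|^2\big)-4Nt/\delta.
\]
Since $\operatorname{tr}A\le N$, we have $\cT\beta=-4N/\delta\le A:\nabla^2\beta$. Hence $u=\beta-f$ satisfies \eqref{ineq} with $S=0$. The function $u_+$ has compact support and tends to $0$ in $L^1$ as $t\to0$. Integrating \eqref{ineq2} gives $u_+=0$.

Thus $f(t,\bar x,v)\ge\beta(t,\bar x,v)\ge\delta/2$ for $|v-\bar v|\le\delta/2$ and $t\le T_0(N,\delta)$. Now apply Lemma \ref{coef}.
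\end{proof}

From now on in this section we assume $T\le T_0$.

\begin{proposition}\label{major}
Let $u\le f$ be regular and satisfy \eqref{ineq}. Suppose that $u_+(t)\to u_0$ in $L^1$ as $t\to0$, and that for some $0\le h'\in\sK$ and $\sigma\ge0$,
\[
u_0\le\jp v^{-14}h',\qquad S\le\sigma\jp v^{-14}G^h_t.
\]
Then, with a constant $C_1$ independent of $h'$ and $\sigma$,
\[
u(t,x,v)\le C_1\jp v^{-9}\big(G^{h'}_t(v)+\sigma tG^h_t(v)\big).
\]
\end{proposition}

\begin{proof}
Fix $z_0$ and put $r=\sqrt{t_0}$. For $0\le s\le t_0$ and $(x,v)\in\R^6$, let
\[
\Phi(s,x,v):=\big(1+r^{-2}|v-v_0|^2+r^{-6}|x-x_0-(s-t_0)v|^2\big)^{-12}.
\]
Then $\cT\Phi=0$, $|\nabla\Phi|\lesssim r^{-1}\Phi$ and $|\nabla^2\Phi|\lesssim r^{-2}\Phi$. Since $\jp v^{-14}\lesssim\jp{v_0}^{-14}(1+|v-v_0|/r)^{14}$, we also have
\begin{equation}\label{Phi}
\jp v^{-14}\int_{\R^3}\Phi\,\dif x\lesssim\jp v^{-14}r^9\big(1+|v-v_0|/r\big)^{-21}\lesssim r^{12}\jp{v_0}^{-14}K_r(v-v_0).
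\end{equation}

We test the second form of \eqref{ineq2} with $\Phi$. This is allowed, because $\Phi$ decays fast and $u_+$, $A$, $b$ are bounded away from $s=0$. By \eqref{up},
\[
\frac{\dif}{\dif s}\int u_+\Phi\le C\big(r^{-2}+r^{-1}s^{-1/2}\big)\int u_+\Phi+\int S\Phi.
\]
The integral of $r^{-2}+r^{-1}s^{-1/2}$ over $(0,t_0)$ equals $3$. The periodization of $\Phi$ in $x$ is bounded, so $\int u_+\Phi\to\int u_0\Phi(0)$ as $s\to0$. Gronwall's lemma, \eqref{Phi} and Lemma \ref{kato}(i) now give
\[
\sup_{s\le t_0}\int u_+\Phi\lesssim r^{12}\jp{v_0}^{-14}\big(G^{h'}_{t_0}(v_0)+\sigma t_0G^h_{t_0}(v_0)\big).
\]

On $Q_{r/2}(z_0)$ we have $\Phi\gtrsim1$. So the average of $u_+$ over this cylinder is at most $Cr^{-12}\sup_s\int u_+\Phi$. On the same cylinder $r^2S\lesssim\sigma t_0\jp{v_0}^{-14}G^h_{t_0}(v_0)$. By \eqref{up} and Lemma \ref{lower}, Lemma \ref{local}(i) applies there with $B=-b$, $c=f$ and $p=1$. It yields the claim.
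\end{proof}

\begin{corollary}\label{reg}
For $0<t\le T$,
\begin{equation}\label{bounds}
f+t^{1/2}\jp v^{-3/2}|\nabla f|+t\jp v^{-3}|\nabla^2f|\lesssim\jp v^{-9}G_t(v).
\end{equation}
On compact sets, the $C^\alpha$ norm of $f$ and the $X$ norm of $\nabla^2f$ are bounded by constants depending only on $N$, $\delta$, $\|h\|_\sK$ and the set. Here $\alpha$ is the exponent of Lemma \ref{local}. If $\nabla^2f$ is only known to belong locally to $X$ with a smaller exponent, we replace $\alpha$ by that exponent, and the constants depend on it too.
\end{corollary}

\begin{proof}
Proposition \ref{major} with $u=f$, $h'=h$ and $S=0$ gives the bound on $f$. Then Lemma \ref{local}(ii) with $r=\sqrt{t_0}/2$ gives
\begin{equation}\label{hol}
|f(z)-f(z_0)|\lesssim\jp{v_0}^{-8}G_{t_0}(v_0)\big(\rho/\sqrt{t_0}\big)^\alpha,\qquad z\in Q_\rho(z_0),\quad\rho\le\sqrt{t_0}/2.
\end{equation}
Let $|x-\tilde x|<\rho^3$ and $|v-\tilde v|<\rho$, with $\rho\le\sqrt t/2$. We have
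\[
A(t,x,v)-A(t,\tilde x,\tilde v)=A[d](v),\qquad d:=f(t,x,\cdot)-f(t,\tilde x,\cdot+\tilde v-v).
\]
By \eqref{hol} and Lemma \ref{kato}(ii), $\|\jp\cdot^3d\|_\sK\lesssim(\rho/\sqrt t)^\alpha$. So Lemma \ref{coef} gives
\[
\big|\Sigma(v)^{-1}\big(A(t,x,v)-A(t,\tilde x,\tilde v)\big)\Sigma(v)^{-1}\big|\lesssim(\rho/\sqrt t)^\alpha.
\]

Now apply the change of variables \eqref{cv}, with $r=\sqrt{t_0}/4$, to $\cT f=A:\nabla^2f+f\cdot f$. By the last display, the matrix $\bar A=\Sigma_0^{-1}A\Sigma_0^{-1}$ is bounded in $X(Q_1)$ uniformly in $z_0$. The same holds for $\bar c=r^2f$, by \eqref{hol} and Lemma \ref{kato}(iii). Theorem \ref{known}(iii) therefore applies. On returning to the original variables, each derivative in $v$ costs a factor $r^{-1}\jp{v_0}^{3/2}$.
\end{proof}

\subsection{Sources in divergence form}

Write $b=b_0+b_1$, where $b_0$ is the part of the convolution integral over $|y|\ge\jp v/2$. By \eqref{bounds} and Lemma \ref{kato}(iii),
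\begin{equation}\label{b01}
|b_0|\lesssim\jp v^{-2},\qquad|b_1|\lesssim\eps_h(t)\,t^{-1/2}\jp v^{-9}.
\end{equation}
In the next proposition the source $\dv F$ has size $G_t/t$, which is not integrable in time. Even so, no logarithm is lost.

\begin{proposition}\label{dual}
Let $\tau\le T$. Let $w$ be regular, with $w,\nabla w,\cT w\in L^2((s,\tau)\times\T^3\times\R^3)$ for each $s>0$, and with $w(t)\to0$ in $L^1$ as $t\to0$. Suppose that on $(0,\tau]$,
\[
\cT w=\dv\big(A\nabla w-b_0w+F\big),\qquad\cell F(t,v)\le E\,t^{-1/2}\jp v^{-7}G_t(v).
\]
Then for all $t\le\tau$ and all $v$,
\[
\cell w(t,v)+\sqrt t\,\cell{\nabla w}(t,v)\lesssim E\,G_t(v).
\]
\end{proposition}

\begin{proof}
Fix $t_0\le\tau$ and $v_0$, and put $r=\sqrt{t_0}$. Let $\varphi_0$ be a function and $\varphi_1$ a vector field, both smooth and compactly supported in $(t_0/2,t_0)\times\T^3\times B_r(v_0)$, with $L^2$ norms at most $1$. The measure of this set is comparable to $r^5$. So it suffices to prove
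\begin{equation}\label{goal}
\Big|\iiint\big(w\varphi_0+r\nabla w\cdot\varphi_1\big)\Big|\lesssim E\,r^{5/2}G_{t_0}(v_0).
\end{equation}

({\sc Step 1}) Let $\Psi(v):=(1+|v-v_0|^2/r^2)^8$. We construct a weak solution of the backward problem
\begin{equation}\label{psi}
-\cT\psi=\dv(A\nabla\psi)+b_0\cdot\nabla\psi+\varphi_0-r\dv\varphi_1,\qquad\psi=0\text{ near }t_0,
\end{equation}
which satisfies
\begin{equation}\label{en}
\sup_s\iint\psi(s)^2\Psi+\iiint|\Sigma\nabla\psi|^2\Psi\lesssim r^2\jp{v_0}^3.
\end{equation}
Mollify $A$ and $b_0$, add $\eps(\Delta_x+\Delta_v)$, and replace $v$ in the transport term by a bounded smooth approximation. The resulting problem is uniformly parabolic and has a smooth, rapidly decaying solution. Multiply it by $\psi\Psi$. We have $A\asymp\Sigma^2\le I$, $|\nabla\Psi|\lesssim\Psi/r$, $|b_0\cdot\nabla\psi|\lesssim|\Sigma\nabla\psi|$ and $|\nabla\psi|\le\jp v^{3/2}|\Sigma\nabla\psi|$. Also $\Psi\asymp1$ on $B_r(v_0)$. Young's inequality gives
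\[
-\frac{\dif}{\dif s}\iint\psi^2\Psi+c\iint|\Sigma\nabla\psi|^2\Psi\lesssim r^{-2}\iint\psi^2\Psi+r^2\jp{v_0}^3\iint\big(\varphi_0^2+|\varphi_1|^2\big).
\]
So \eqref{en} holds uniformly in the approximation, and we take a weak limit.

({\sc Step 2}) We show that for $s\le t_0$ and $v_1\in\R^3$,
\begin{equation}\label{grad}
\cell{\nabla\psi}(s,v_1)\lesssim s^{-1/2}(s/t_0)^{\alpha/2}\,r^{-1/2}\jp{v_0}^{3/2}\jp{v_1}^5\,\Psi(v_1)^{-1/2}.
\end{equation}
For $s\ge t_0/256$ this follows directly from \eqref{en}. Let $s<t_0/256$, and put $\rho=\sqrt s$ and $z=(s/2,x,v_1)$.

The reflection $(t,x,v)\mapsto(-t,-x,v)$ turns \eqref{psi} into a forward equation. So Lemma \ref{local} applies, with $B=b_0$ and $c=S=0$, on the reflected cylinders
\[
Q^+_R(z):=\{s/2\le t'<s/2+R^2,\ |x'-x-(t'-s/2)v_1|<R^3,\ |v'-v_1|<R\}
\]
as long as they stay before time $t_0/2$. Every point of $Q^+_{r/8}(z)$ is the base point of a reflected cylinder of radius $r/8$ contained in $Q^+_{r/4}(z)$. Part (i) of the lemma with $p=2$, applied to $\psi_\pm$, and then part (ii) give
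\[
\sup_{Q^+_{r/8}(z)}\psi^2\lesssim\jp{v_1}^5\fint_{Q^+_{r/4}(z)}\psi^2,\qquad
\sup_{Q^+_{2\rho}(z)}|\psi-\psi(z)|^2\lesssim\jp{v_1}^7(\rho/r)^{2\alpha}\fint_{Q^+_{r/4}(z)}\psi^2.
\]
By \eqref{en}, the first bound also shows that $\psi$ is bounded near time $0$.

Next use the local energy estimate for $\psi-\psi(z)$, as in \cite[Proposition 9]{GM}. We take a cutoff $\chi$ for $Q_\rho^+(z)\subset Q^+_{2\rho}(z)$ with $|\nabla\chi|^2+|\cT\chi|\lesssim\rho^{-2}$. This gives
\[
\fint_{Q^+_\rho(z)}|\nabla\psi|^2\lesssim\jp{v_1}^3\fint_{Q^+_\rho(z)}|\Sigma\nabla\psi|^2\lesssim\jp{v_1}^3\rho^{-2}\fint_{Q^+_{2\rho}(z)}|\psi-\psi(z)|^2.
\]
We combine the two estimates and integrate over $x\in\T^3$. By periodicity and Fubini's theorem, the averages over balls in $x$ become integrals over $\T^3$. Hence
\[
\cell{\nabla\psi}(s,v_1)^2\lesssim\jp{v_1}^{10}s^{-1}(s/t_0)^\alpha r^{-3}\sup_{s'}\int_{\T^3}\int_{B_r(v_1)}\psi(s')^2.
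\]
Now \eqref{grad} follows from \eqref{en}.

({\sc Step 3}) Let $\theta(t)$ be a smooth nondecreasing function which vanishes near $0$ and equals $1$ for $t\ge s_0$, where $s_0<t_0/256$. We use $\theta w$ as a test function in \eqref{psi}. This is justified by truncation in $v$ and mollification, because $w,\nabla w,\cT w\in L^2$ on the support of $\theta$ and $\psi,\nabla\psi\in L^2$. The terms containing $A$ and $b_0$ cancel, and we obtain
\[
\iiint\big(w\varphi_0+r\nabla w\cdot\varphi_1\big)=\iiint\theta'w\psi-\iiint\theta F\cdot\nabla\psi.
\]
The first term on the right tends to $0$ as $s_0\to0$, since $\psi$ is bounded near time $0$ and $w(t)\to0$ in $L^1$.

For the second term, note that
\[
\jp{v_0}^{3/2}\jp{v_1}^{-2}\Psi(v_1)^{-1/2}\lesssim r^3K_r(v_0-v_1).
\]
By \eqref{c2}, \eqref{grad} and Lemma \ref{kato}(i), for every $s\le t_0$,
\[
\int_{s/2}^s\iint|F||\nabla\psi|\lesssim E\,(s/t_0)^{\alpha/2}r^{5/2}(K_r*G_s)(v_0)\lesssim E\,(s/t_0)^{\alpha/2}r^{5/2}G_{t_0}(v_0).
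\]
Summing over $s=2^{-i}t_0$, $i\ge0$, proves \eqref{goal}.
\end{proof}

\section{Well-posedness of the Landau--Coulomb equation}\label{sec5}

We can now state the main result in full.

\begin{theorem}\label{full}
Let $0\le h\in\sK$ and $\delta\in(0,1]$. There are $T\in(0,1]$ and $C>0$, depending only on $h$ and $\delta$, such that the following hold for all $f_0$ satisfying {\bf(H1)} and {\bf(H2)}.

\noindent{\bf(Existence)} Equation \eqref{L} has a solution $f$ on $(0,T]$, and
\begin{equation}\label{final}
f+t^{1/2}\jp v^{-3/2}|\nabla f|+t\jp v^{-3}|\nabla^2f|\le C\jp v^{-9}\big(K_{\sqrt t}*h\big)(v).
\end{equation}
In particular $t\|f(t)\|_{L^\infty}\to0$ as $t\to0$. If $h\in L^p$, then $\|f(t)\|_{L^\infty}\lesssim t^{-3/(2p)}\|h\|_{L^p}$.

\noindent{\bf(Uniqueness)} Every solution on $(0,T']$ with datum $f_0$ equals $f$ on $(0,T\wedge T']$.

\noindent{\bf(Stability)} If $f_0^n$ satisfy {\bf(H1)} and {\bf(H2)} with the same $h$ and $\delta$, and $f_0^n\to f_0$ in $L^1$, then the corresponding solutions converge to $f$ in $C([0,T];L^1)$.
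\end{theorem}

\subsection{A priori estimates and compactness}

\begin{lemma}\label{boot}
Let $h\in\sK$ satisfy $h\ge\jp v^{-4}$, and put $N=\|h\|_\sK+2$. There is $T=T(h,\delta)\le T_0(N,\delta)$ with the following property. If $g_0\in C_c^\infty$ satisfies {\bf(H1)} and {\bf(H2)}, then the solution $g$ of Theorem \ref{smooth} exists on $[0,T]$, and $N(g)\le N$ on this interval.
\end{lemma}

\begin{proof}
The function
\[
n(t):=\sup_x\Big(\|\jp\cdot^3g(t,x,\cdot)\|_\sK+t\|\jp\cdot^3g(t,x,\cdot)\|_{L^\infty}\Big)
\]
is continuous on $[0,T^*)$, and $n(0)\le\|h\|_\sK$. Suppose that $n\le N$ on $[0,T_1]$, where $T_1<T^*$ and $T_1\le T_0(N,\delta)$. By Proposition \ref{major},
\begin{equation}\label{first}
g\le C_1\jp v^{-9}G^h_t\qquad\text{on }(0,T_1].
\end{equation}

Let $\eta>0$. Choose $0\le\phi\in C_c^\infty(\R^3)$ with $\|h-\phi\|_\sK\le\eta$, and put $u=g-\jp v^{-14}\phi$. Then $u\le g$ and $u_+(0)\le\jp v^{-14}|h-\phi|$. Moreover, $u$ satisfies \eqref{ineq}, with the coefficients of $g$ and with $S=|\cQ(g,\jp v^{-14}\phi)|$. This source has compact support in $v$, and $G^h_t\gtrsim\jp v^{-4}$. So \eqref{first} gives $S\le\sigma\jp v^{-14}G^h_t$, where $\sigma$ depends only on $\phi$, $h$ and $\delta$. A second application of Proposition \ref{major} yields
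\begin{equation}\label{second}
g\le\jp v^{-14}\phi+C_1\jp v^{-9}\big(G_t^{|h-\phi|}+\sigma tG_t^h\big).
\end{equation}

We estimate the $\sK$ norm by \eqref{second} and the $L^\infty$ norm by \eqref{first}. By Lemma \ref{kato},
\[
n(t)\le\|h\|_\sK+\eta+CC_1\big(\eta+\sigma t\|h\|_\sK\big)+C_1\eps_h(t),\qquad t\le T_1.
\]
The constant $C_1$ does not depend on $\eta$. We first choose $\eta$, which fixes $\phi$ and $\sigma$. Then we choose $T\le T_0$ so that the right side is at most $N-1$ for $t\le T$.

By continuity, $n\le N-1$ on $[0,T]\cap[0,T^*)$, and \eqref{first} holds there. Hence $\jp v^9g\lesssim1/t$. The continuation criterion of Theorem \ref{smooth} gives $T^*>T$.
\end{proof}

\begin{lemma}\label{comp}
Let $T\le T_0(N,\delta)$, and let $f^n$ be solutions on $(0,T]$ with $N(f^n)\le N$. Assume that $\nabla^2f^n\in X$ locally, with the exponent $\alpha$ given by Lemma \ref{local}. Assume also that the data satisfy {\bf(H1)} and {\bf(H2)} with the same $h$ and $\delta$, and converge in $L^1$ to $f_0$. Then a subsequence converges in $C([0,T];L^1)$ to a solution $f$ with datum $f_0$. This solution has $N(f)\le N$, and $\nabla^2f\in X$ locally with the same exponent.
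\end{lemma}

\begin{proof}
By Corollary \ref{reg} and the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly for $t>0$ to some $f$. By interpolation, $\nabla f^n$ and $\nabla^2f^n$ also converge locally uniformly. The bound \eqref{bounds} controls large velocities. Therefore $A[f^n]\to A[f]$ locally uniformly, and $f^n\to f$ in $C([s,T];L^1)$ for each $s>0$. So $f$ is regular and satisfies the equation, and Fatou's lemma gives $N(f)\le N$.

It remains to control small times. For $\phi\in C_c^\infty(\T^3\times\R^3)$,
\[
\cT(f^n-\phi)=\cQ(f^n,f^n-\phi)+\cQ(f^n,\phi)-v\cdot\nabla_x\phi.
\]
The last two terms are bounded in $L^1$, uniformly in $n$ and $t$. By \eqref{contr},
\[
\|f^n(t)-f_0\|_{L^1}\le\|f_0^n-f_0\|_{L^1}+2\|f_0-\phi\|_{L^1}+C_\phi t.
\]
Since $\phi$ is arbitrary, $f(t)\to f_0$ in $L^1$, and the convergence $f^n\to f$ is uniform on $[0,T]$.
\end{proof}

\subsection{Proof of Theorem \ref{full}}

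\begin{proof}
{\bf(Existence)} Let $\vartheta_n$ be standard mollifiers on $\R^3$, with radii at most $\delta/2$ and tending to $0$. We choose them so that $\sum_n\|\vartheta_n*h-h\|_\sK<\infty$. Put
\[
h^*:=2^{14}\Big(h+\sum_n|\vartheta_n*h-h|\Big)+\jp v^{-4}\in\sK.
\]
Let $f_0^n$ be the mollification of $f_0\one_{|v|\le n}$ by $\vartheta_n$ in both $x$ and $v$. For $n\ge2/\delta$, these data satisfy {\bf(H1)} and {\bf(H2)} with $h^*$ and $\delta/2$. They converge to $f_0$ in $L^1$.

Lemmas \ref{boot} and \ref{comp} give a solution $f$ on $(0,T]$ with $N(f)\le N$. Here $N=\|h^*\|_\sK+2$ and $T\le T_0(N,\delta/2)$ depend only on $h$ and $\delta$. Corollary \ref{reg}, applied to $f$ with the original $h$, gives \eqref{final}. The two decay statements follow from Lemma \ref{kato}(iii) and H\"older's inequality.

\medskip
\noindent{\bf(Uniqueness)} We now call $g$ the solution just constructed, and let $f$ be any solution on $(0,T']$ with the same datum. The results of Section \ref{sec4} apply to both on some interval $(0,\tau_0]$. In this part, constants may depend on $f$, $g$ and $h$, but not on the parameters $\tau$ and $\lambda$ introduced below.

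Let $w=f-g$. For $\tau\le\tau_0$ define
\[
D:=\sup_{0<t\le\tau,\ v\in\R^3}\frac{\cell w(t,v)+\sqrt t\,\cell{\nabla w}(t,v)}{G_t(v)}.
\]
By \eqref{bounds} and Lemma \ref{kato}(i), $D<\infty$. By \eqref{bounds} again, $w,\nabla w,\cT w\in L^2$ away from $t=0$. Also $w(t)\to0$ in $L^1$. With $A$, $b_0$ and $b_1$ the coefficients of $f$,
\begin{equation}\label{weq}
\cT w=\dv\big(A\nabla w-b_0w+F\big),\qquad F:=A[w]\nabla g-b[w]g-b_1w.
\end{equation}

({\sc Step 1}) By \eqref{c1} and Lemma \ref{kato}, for $t\le\tau$,
\begin{equation}\label{crude}
\cell{A[w]}\lesssim D,\qquad\cell{b[w]}\lesssim D\,\eps_h(t)\,t^{-1/2}.
\end{equation}
We use the pointwise bounds \eqref{bounds} for $g$ and $\nabla g$, and \eqref{b01} for $b_1$. This gives
\begin{equation}\label{F}
\cell F(t,v)\lesssim\Big(\cell{A[w]}(t,v)+D\,\eps_h(t)\Big)\,t^{-1/2}\jp v^{-7}G_t(v).
\end{equation}

({\sc Step 2}) We improve the first bound in \eqref{crude}. Rewrite \eqref{weq} as
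\[
(\cT-\Delta)w=\dv H,\qquad H:=(A-I)\nabla w-b_0w+F.
\]
By \eqref{crude} and \eqref{F}, $\cell H\lesssim D\,t^{-1/2}G_t$. Duhamel's formula holds in $L^2$ from any initial time $s>0$. We let $s\to0$ in $L^1$, using $w(s)\to0$ and the pointwise bound $|H|\lesssim t^{-1/2}G_t$, which follows from \eqref{bounds}. This yields $w=\sI H$.

For $\lambda\in(0,1/2)$, let $a_\lambda=\chi_\lambda a$. Here $\chi_\lambda\in C_c^\infty(\R^3\setminus\{0\})$ takes values in $[0,1]$ and equals $1$ for $2\lambda\le|y|\le1/\lambda$. By \eqref{c1} and Lemma \ref{kato}(ii),
\[
\cell{(a-a_\lambda)*w}\lesssim D\big(\kappa_h(2\lambda)+\lambda\big).
\]
Proposition \ref{avg}, applied to each entry of $a_\lambda$, gives $\cell{a_\lambda*w}\lesssim D\,\omega_\lambda(t)$, where $\omega_\lambda(t)\to0$ as $t\to0$ for fixed $\lambda$. Therefore
\begin{equation}\label{Aw}
\cell{A[w]}(t,v)\lesssim D\big(\kappa_h(2\lambda)+\lambda+\omega_\lambda(t)\big).
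\end{equation}

({\sc Step 3}) Insert \eqref{Aw} into \eqref{F}, and apply Proposition \ref{dual} to \eqref{weq}. We get
\[
D\le CD\Big(\kappa_h(2\lambda)+\lambda+\sup_{t\le\tau}\big(\omega_\lambda(t)+\eps_h(t)\big)\Big).
\]
Choose first $\lambda$ and then $\tau$ so small that the right side is at most $D/2$. Since $D<\infty$, we obtain $D=0$. That is, $f=g$ on $(0,\tau]$.

({\sc Step 4}) For later times we use $\cT w=\cQ(f,w)+\cQ(w,g)$. By Fubini's theorem and \eqref{final} for $g$,
\[
\|\cQ(w,g)(t)\|_{L^1}\lesssim\Big(\sup_x\|\nabla^2g(t,x,\cdot)\|_\sK+\|g(t)\|_{L^\infty}\Big)\|w(t)\|_{L^1}\lesssim t^{-1}\|w(t)\|_{L^1}.
\]
The estimate \eqref{contr} needs no lower bound on $A[f]$, so it holds on all of $[\tau,T\wedge T']$. Gronwall's lemma gives $w=0$ there.

\medskip
\noindent{\bf(Stability)} The solutions constructed from $f_0^n$ satisfy the hypotheses of Lemma \ref{comp}, with $N$, $h^*$ and $\delta/2$ as in the existence part. So every subsequence has a further subsequence which converges in $C([0,T];L^1)$ to a solution with datum $f_0$. By uniqueness this limit is $f$. Hence the whole sequence converges.
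\end{proof}

\begin{thebibliography}{HST20}

\bibitem[AS82]{AS} M. Aizenman and B. Simon, Brownian motion and Harnack inequality for Schr\"odinger operators. \emph{Comm. Pure Appl. Math.} 35 (1982).

\bibitem[Ar67]{Ar} D. G. Aronson, Bounds for the fundamental solution of a parabolic equation. \emph{Bull. Amer. Math. Soc.} 73 (1967).

\bibitem[Bo02]{Bo} F. Bouchut, Hypoelliptic regularity in kinetic equations. \emph{J. Math. Pures Appl.} 81 (2002).

\bibitem[CSS18]{CSS} S. Cameron, L. Silvestre and S. Snelson, Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

\bibitem[DS26]{DS} D. Deng and S. Sakamoto, Uniqueness and zeroth-order analysis of weak solutions to the non-cutoff Boltzmann equation. arXiv:2602.15601.

\bibitem[DGGL24]{DGGL} L. Desvillettes, W. Golding, M. P. Gualdani and A. Loher, Production of the Fisher information for the Landau--Coulomb equation with $L^1$ initial data. Preprint, 2024.

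\bibitem[DLSS21]{DLSS} R. Duan, S. Liu, S. Sakamoto and R. M. Strain, Global mild solutions of the Landau and non-cutoff Boltzmann equations. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem[Fo10]{Fo} N. Fournier, Uniqueness of bounded solutions for the homogeneous Landau equation with a Coulomb potential. \emph{Comm. Math. Phys.} 299 (2010).

\bibitem[GGL25]{GGL} W. Golding, M. P. Gualdani and A. Loher, Global smooth solutions to the Landau--Coulomb equation in $L^{3/2}$. \emph{Arch. Ration. Mech. Anal.} 249 (2025).

\bibitem[GHS26]{GHS} W. Golding, C. Henderson and L. Silvestre, Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations. arXiv:2605.20426.

\bibitem[GIMV19]{GIMV} F. Golse, C. Imbert, C. Mouhot and A. Vasseur, Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 19 (2019).

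\bibitem[GLPS88]{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76 (1988).

\bibitem[GM22]{GM} J. Guerand and C. Mouhot, Quantitative De Giorgi methods in kinetic theory. \emph{J. \'Ec. polytech. Math.} 9 (2022); arXiv:2103.09646.

\bibitem[GS25]{GS} N. Guillen and L. Silvestre, The Landau equation does not blow up. \emph{Acta Math.} 234 (2025).

\bibitem[Gu02]{Gu} Y. Guo, The Landau equation in a periodic box. \emph{Comm. Math. Phys.} 231 (2002).

\bibitem[HZZZ21]{HZZZ} Z. Hao, X. Zhang, R. Zhu and X. Zhu, Singular kinetic equations and applications. arXiv preprint, 2021; \emph{Ann. Probab.} 52 (2024).

\bibitem[HS20]{HS} C. Henderson and S. Snelson, $C^\infty$ smoothing for weak solutions of the inhomogeneous Landau equation. \emph{Arch. Ration. Mech. Anal.} 236 (2020).

\bibitem[HST19]{HST19} C. Henderson, S. Snelson and A. Tarfulea, Local existence, lower mass bounds, and a new continuation criterion for the Landau equation. \emph{J. Differential Equations} 266 (2019).

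\bibitem[HST20]{HST20} C. Henderson, S. Snelson and A. Tarfulea, Local solutions of the Landau equation with rough, slowly decaying initial data. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020).

\bibitem[HW24]{HW} C. Henderson and W. Wang, Kinetic Schauder estimates with time-irregular coefficients and uniqueness for the Landau equation. \emph{Discrete Contin. Dyn. Syst.} 44 (2024); arXiv:2205.12930.

\bibitem[Ji24]{Ji} S. Ji, Dissipation estimates of the Fisher information for the Landau equation. Preprint, 2024.

\bibitem[Ka84]{Ka} T. Kato, Strong $L^p$-solutions of the Navier--Stokes equation in $\R^m$, with applications to weak solutions. \emph{Math. Z.} 187 (1984).

\bibitem[KS26]{KS} C. Kim and J. Seo, Boundary-driven nonequilibrium for the Coulomb Landau equation. arXiv:2610.30111.

\bibitem[OW26]{OW} Z. Ouyang and L. Wu, Global well-posedness of Landau equation in bounded domains. arXiv:2610.40517.

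\bibitem[PP04]{PP} A. Pascucci and S. Polidoro, The Moser's iterative method for a class of ultraparabolic equations. \emph{Commun. Contemp. Math.} 6 (2004).

\bibitem[Wa26]{Wa26} W. Wang, Weak-strong uniqueness for the Landau equation. arXiv:2611.27178.

\end{thebibliography}

\end{document}
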